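\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.3in]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{mainthm}{Main Theorem}
\newtheorem*{stratthm}{Stratified Theorem}
\newtheorem*{question}{Question}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\T}{\mathbb T}
\newcommand{\bA}{\mathbf A}
\newcommand{\bB}{\mathbf B}
\newcommand{\bE}{\mathbf E}
\newcommand{\bF}{\mathbf F}
\newcommand{\bH}{\mathbf H}
\newcommand{\bP}{\mathbf P}
\newcommand{\Wh}{\mathbf{Wh}}
\newcommand{\sH}{\mathcal H}
\newcommand{\sG}{\mathcal G}
\newcommand{\id}{\mathrm{id}}
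\newcommand{\str}{\mathrm{str}}
\DeclareMathOperator*{\colim}{colim}
\DeclareMathOperator*{\hocolim}{hocolim}
\DeclareMathOperator{\cofib}{cofib}

\title[The equivariant parametrized $h$-cobordism theorem]{The equivariant parametrized $h$-cobordism theorem, the topological case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a finite group and $M$ a locally linear topological $G$-manifold. We show that the stable space of equivariant $h$-cobordisms on $M$ is the infinite loop space of the fiber of the assembly map in nonconnective equivariant $A$-theory. We prove the corresponding theorem for all locally conelike stratified spaces. When the strata are smoothable, it computes the unstable pseudoisotopy groups from $\pi_2$ up to Igusa's stable range. The main geometric input is a transfer of pseudoisotopies from a stratum to the ambient space, which exists even when the stratum has no tubular neighborhood.
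\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The stable parametrized $h$-cobordism theorem of Waldhausen, Jahren and Rognes \cite{WJR} comes in two forms. For a smooth manifold $N$, the stable space of $h$-cobordisms is the infinite loop space of the fiber of the unit $\Sigma^\infty N_+\to\bA(N)$. For a topological manifold, the unit is replaced by the assembly map $N_+\wedge\bA(*)\to\bA(N)$. It is the second form that ties homeomorphism groups to the Farrell--Jones conjecture.

For a finite group $G$, the first form now has an equivariant counterpart. Malkiewich and Merling \cite{MM19} constructed a $G$-spectrum $\bA_G(M)$, whose fixed points are by \cite{BD}
\begin{equation}\label{tomdieck}
\bA^G(M)=\bigvee_{(H)\leq G}\bA(M^H_{hWH}).
\end{equation}
The wedge runs over conjugacy classes, and $WH=N_GH/H$. In \cite{MM22} they showed that on fixed points, the fiber of $\Sigma^\infty_GM_+\to\bA_G(M)$ gives a product of nonequivariant stable $h$-cobordism spaces. Goodwillie, Igusa, Malkiewich and Merling \cite{GIMM} recently completed this program, by proving that the stable space of smooth equivariant $h$-cobordisms is the same product.

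The second form cannot be reached in this way. The fixed sets of a locally linear action need not have tubular neighborhoods, or even equivariant mapping cylinder neighborhoods \cite{Q82}. Moreover the product formula is false: by an example of Weinberger, it already fails on $\pi_0$. The introduction of \cite{GIMM} records this example and leaves the following open.

\begin{question}
Does algebraic $K$-theory describe the higher homotopy groups of the space of equivariant topological $h$-cobordisms?
\end{question}

We show that it does. From now on $\bA$ denotes \emph{nonconnective} $A$-theory, and $\bA^G$ is defined by \eqref{tomdieck}. Let
\[ \bA^G_\%(M)=B\big(\bA^G(G/-),\mathcal O(G)_+,M^{-}_+\big)\longrightarrow\bA^G(M) \]
be the equivariant assembly map, whose source is a bar construction over the orbit category \cite{DL}, \cite[\S3]{MM22}. Let $\sH^\infty_G(M)$ be the space of invertible equivariant topological $h$-cobordisms on $M$, stabilized by representation discs. For compact $M$, invertibility is automatic after stabilization (Remark \ref{invertible}). The following is Theorem \ref{equivariant_thm} combined with Proposition \ref{hcob}.

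\begin{mainthm}
Let $M$ be a locally linear topological $G$-manifold. There is a fiber sequence of spectra
\[ \bH^G(M)\longrightarrow\bA^G_\%(M)\longrightarrow\bA^G(M) \]
with $\Omega^\infty\bH^G(M)\simeq\sH^\infty_G(M)$.
\end{mainthm}

We make no assumption of smoothability or compactness, and none on dimensions or gaps. Negative $K$-groups cannot be left out, since they contribute in arbitrarily high degrees (Example \ref{negativeK}). The theorem also gives a geometric meaning to the Farrell--Jones assembly map for groups with torsion. For instance, $\sH^\infty_G(M)$ has trivial rational homotopy groups when $G$ acts by isometries on a closed nonpositively curved manifold (Corollary \ref{npc}).

Most of the proof does not use the group. It applies to Siebenmann's locally conelike stratified spaces, or CS sets. These include polyhedra, Whitney stratified sets such as real and complex varieties, and orbifolds. If $X$ is a CS set with strata $X_i$, put $\bA^\str(U)=\bigvee_i\bA(U\cap X_i)$ for open $U\subseteq X$, and define
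\[ \Wh^\str(X)=\cofib\Big(\hocolim_{B}\bA^\str(B)\longrightarrow\bA^\str(X)\Big), \]
where $B$ runs over the poset of conical charts. Let $P(X)$ be the group of compactly supported stratum-preserving pseudoisotopies of $X$, and let $\bP(X)$ be the associated stable pseudoisotopy spectrum. Theorems \ref{stratified_thm} and \ref{range} say the following.

\begin{stratthm}
For every CS set $X$ there is an equivalence $\bP(X)\simeq\Sigma^{-2}\Wh^\str(X)$. If the nonempty strata are smoothable and have dimension at least $\max(2r+7,3r+4)$, then
\[ \pi_qP(X)\cong\pi_{q+2}\Wh^\str(X)\qquad\text{for }2\leq q<r. \]
\end{stratthm}

The classification of individual $h$-cobordisms in this setting is due to Steinberger \cite{Ste} and Quinn \cite{Q88}, and Weinberger \cite{Wei} expresses it through an assembly map. For pseudoisotopies, Anderson and Hsiang \cite{AH} discovered the role of germs along strata, bounded homeomorphisms and negative $K$-theory. Quinn \cite{Q82,Q86} showed that controlled pseudoisotopy is a homology theory, and neighborhood germs in spaces with two strata are classified in \cite{HTWW}. Our excision result, Theorem \ref{excision}, is a close relative of this work. By itself it leads only to a filtration of $\bP(X)$. To obtain the homotopy type one has to solve the extension problems, and for the Main Theorem one has to do so compatibly with stabilization by representations.

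The proof treats $\bP$ as a functor on open subsets. For each stratum we construct a transfer from its pseudoisotopies to those of the ambient space, using a cone bundle neighborhood that exists after stabilization. In the smooth category the sum of such maps is an equivalence \cite{GIMM}. In the topological category we show instead that its fiber is a cosheaf. Since $\bP$ vanishes on cones by the Alexander trick, this cosheaf has to be the source of the assembly map. The only link to $K$-theory that we use is the nonequivariant theorem for manifolds. As in \cite{GIMM}, the comparison takes place on fixed points, and we do not build a genuine $G$-spectrum out of $h$-cobordisms.

In Section \ref{sec:spectra} we define the pseudoisotopy spectra and $h$-cobordism spaces. Section \ref{sec:germs} proves excision, and Section \ref{sec:transfer} constructs the transfer. In Section \ref{sec:assembly} we identify the fiber of the assembly map and give examples. One of them shows that the product formula also fails in the PL category, where \cite{GIMM} suggests that it may hold. Section \ref{sec:range} establishes the stable range.

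\section{Pseudoisotopies of stratified spaces}\label{sec:spectra}

We begin with a model for pseudoisotopy spectra in which stabilization, restriction and extension by the identity are strict homomorphisms. The spaces whose homeomorphisms we study are locally compact, separable and metrizable. Functors to spectra, and maps between such functors, are understood in the $\infty$-categorical sense.

\subsection{Stratified spaces and isotopies}
A \emph{filtered space} has a finite filtration by closed subsets, whose successive differences are its \emph{strata}. Homeomorphisms and open embeddings always preserve strata, and they are equivariant when a finite group is acting. We write $cL$ for the open cone on a compact filtered space $L$, with the vertex as lowest stratum.

\begin{defn}
A \emph{CS set} \cite{Sie} is a filtered space $X$ with strata $X_0,X_1,\dots$ such that every point of $X_i$ has an open neighborhood of the form $\R^i\times cL$, called a \emph{conical chart}. Here $\R^i$ corresponds to $X_i$, and $L$ is a compact, possibly empty, CS set with fewer strata. A \emph{closed stratum} is a closed subset $Y\subseteq X$ that agrees, near each of its points, with the stratum through that point.
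\end{defn}

The lowest nonempty stratum is a closed stratum. The product of a CS set and a manifold with boundary is a CS set, once the boundary is split off into separate strata.

An \emph{isotopy} is a continuous family $h_t$, $t\in\Delta^q$, which is the identity (or the inclusion) at the vertex $0$. We take this vertex to be the origin.

\begin{thm}[Siebenmann, Edwards--Kirby]\label{isotopy}\hfill
\begin{enumerate}
\item Let $Z$ be a CS set and $C\subseteq Z$ a closed set with relatively compact complement. Let $f$ be an isotopy of open embeddings of a neighborhood of $C$ into $Z$, equal to the inclusion outside a compact subset of $Z$. Then some isotopy of $Z$ agrees with $f$ near $C$.
\item A compactly supported isotopy of a manifold with boundary is a finite composite of isotopies, each with compact support in a member of a prescribed open cover.
\end{enumerate}
\end{thm}

Part (1) is the isotopy extension theorem \cite[Theorem 6.5]{Sie}. Part (2) is \cite[Corollary 1.3]{EK}, whose proof applies to $t\in\Delta^q$ because the deformations in \cite[Theorem 5.1]{EK} are canonical.

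In any simplicial group, we call a simplex an isotopy if its zeroth vertex is the identity. Every simplex of the identity component is a face of an isotopy. This has two consequences that we use throughout. If the image of a homomorphism contains all isotopies, then its kernel is its homotopy fiber. If $A,B\leq C$ and every isotopy in $C$ lies in $AB$, then the square formed by $A\cap B$, $A$, $B$ and $C$ is homotopy cartesian. Indeed, the map $A\times B\to C$, $(a,b)\mapsto ab^{-1}$, is a principal $(A\cap B)$-bundle over its image, which contains the identity component.

\subsection{The pseudoisotopy spectrum}
Put $J_k=I^k\times[0,\infty)$. This is homeomorphic to a half-space.

\begin{defn}
For a filtered space $X$, let $P^k_n(X)$ be the following simplicial group. A $q$-simplex is a $\Delta^q$-family of homeomorphisms of $X\times J_k\times\R^n$ that moves the $\R^n$-coordinate by a bounded amount, and is the identity outside $K\times\R^n$ for some compact set $K$. We put
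\[ P(X)=P^0_0(X),\qquad P_n(X)=P_n^\infty(X)=\colim_kP^k_n(X), \]
where the colimit is taken along $h\mapsto h\times\id_I$.
\end{defn}

These groups are covariant for open embeddings, and they restrict to closed strata. For any compact space $D$ there is a \emph{stabilization} $P^k_n(X)\to P^k_n(X\times D)$, given by $h\mapsto h\times\id_D$.

Fix a homeomorphism $\kappa\colon[0,1]\times[0,\infty)\to[0,\infty)^2$ that is the identity on $0\times[0,\infty)$ and on $[0,1]\times0$. Applied to the radial coordinate and the last coordinate of $J_k$, it identifies the product of a closed cone and $J_k$ with the product of the open cone and $J_k$. In particular, for every representation $V$,
\begin{equation}\label{kappa}
P^k_n(X\times D(V))\cong P^k_n(X\times V).
\end{equation}

\begin{lem}\label{basic}\hfill
\begin{enumerate}
\item If $X$ is an open cone, for example a conical chart or a representation, then $P^k_n(X)$ is contractible.
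\item Let $U\subseteq X$ be open. Suppose that every compact subset of $X\times J_0$ can be moved into $U\times J_0$ by an isotopy of open self-embeddings that map $U\times J_0$ into itself. Then $P^k_n(U)\to P^k_n(X)$ is an equivalence. This applies to $X\times(0,1)\subseteq X\times I$.
\item The stabilization $P_n(X)\to P_n(X\times I)$ is an equivalence.
\end{enumerate}
\end{lem}

\begin{proof}
(1) This is the Alexander trick. The space $X\times J_k$ is again a cone. Conjugate by simultaneous scaling of this cone and of $\R^n$. As the scale tends to $0$, the set $K$ shrinks to the vertex and the bound tends to $0$, so the conjugates converge to the identity.

(2) Conjugating by the isotopy and extending by the identity deforms any finite subcomplex into $P^k_n(U)$. Simplices of $P^k_n(U)$ stay in $P^k_n(U)$. In the example, $\kappa$ identifies $(0,1)\times J_0$ with the complement of $\{(v,0):|v|\geq1\}$ in $\R\times J_0$, and we shrink the coordinate $v$.

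(3) Reindexing identifies $P_n(X\times I)$ with $P_n(X)$. On $P^k_n(X)$ the map then differs from the standard inclusion by a symmetry of $I^{k+1}$. We may compose this symmetry with the reflection in the unused coordinate, so we may assume that it is isotopic to the identity.
\end{proof}

Let $B=P^k_{n+1}(X)$. Let $B_+$ and $B_-$ be the normal subgroups of simplices supported in $x_{n+1}\geq-c$ and in $x_{n+1}\leq c$ respectively, for some $c$. They are contractible, by translating the support to infinity. Their intersection is $P^k_n(X\times\R)$. We obtain natural maps
\begin{equation}\label{structure}
P^{k+1}_n(X)=P^k_n(X\times I)\xleftarrow{\ \sim\ }P^k_n(X\times\R)\longrightarrow\Omega P^k_{n+1}(X).
\end{equation}

\begin{defn}
The \emph{pseudoisotopy spectrum} $\bP(X)$ is the spectrum associated to the spaces $P_n(X)$ and the maps \eqref{structure}.
\end{defn}

For manifolds this is the usual nonconnective delooping \cite{Hat,WW}.

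\subsection{Wrapping around a torus}
Isotopy extension is only available with compact supports. We reduce to that case by the classical wrapping, or belt buckle, trick; compare \cite{AH,WW}. Let $\mathsf t_s$ denote translation by $s$ in the coordinate $x_j$ of $\R^n$.

\begin{lem}\label{wrap}
Let $\ell>6b$. To each simplex $h$ of $P^k_n(X)$ that moves $x_j$ by at most $b$, one can assign a simplex $\hat h$ and a homotopy from $h$ to $\hat h$, so that $\hat h$ commutes with $\mathsf t_\ell$ and agrees with $h$ near $x_j=0$. The construction commutes with simplicial operators, stabilization, open embeddings and restriction to closed strata. It preserves the identity, and it preserves periodicity and support conditions in the other coordinates.
\end{lem}

\begin{proof}
Choose a homeomorphism $\lambda$ of the $x_j$-axis with $\lambda(x)=x-\ell$ for $x\leq\ell/3$ and $\lambda(x)=x$ for $x\geq2\ell/3$. Put
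\[ g=h\circ(\lambda^{-1}h^{-1}\lambda)\circ(\mathsf t_\ell h\mathsf t_{-\ell}). \]
For $x_j\leq\ell/3-2b$ the last two factors cancel, so $g=h$. For $x_j\geq2\ell/3+2b$ the first two cancel, so $g=\mathsf t_\ell h\mathsf t_{-\ell}$. Thus $g$ maps the slab $0<x_j\leq\ell$ onto $\mathsf t_\ell E\setminus E$, where $E=h(\{x_j\leq0\})$, and this is a fundamental domain for $\mathsf t_\ell$. So the restriction of $g$ to the slab extends to a periodic homeomorphism $\hat h$, which agrees with $h$ near $x_j=0$.

The homeomorphism $\hat h^{-1}h$ is the identity near $x_j=0$. It preserves the two sides, because it is the identity far out in $J_k$. Write it as $h_+h_-$, with $h_\pm$ supported in $\pm x_j>0$. The homotopy is $\hat h\,(\mathsf t_sh_+\mathsf t_{-s})(\mathsf t_{-s}h_-\mathsf t_s)$ for $s\in[0,\infty]$. The remaining claims can be read off from these formulas.
\end{proof}

We use the lemma as follows. Consider a finite homotopy limit of the groups $P^k_n(-)$, or of their subgroups $B_\pm$, along maps of the kinds listed. An element of one of its homotopy groups involves only finitely many simplices. Wrapping one coordinate at a time, we see that it comes from the same limit of the subgroups of periodic homeomorphisms, for suitable periods. The subgroup of $P^k_n(X)$ that has given periods in all $n$ coordinates is $P^k_0(X\times\T^n)$.

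\begin{prop}\label{omega}
If $X$ is a CS set, then $P^k_n(X\times\R)\to\Omega P^k_{n+1}(X)$ is an equivalence for all $k$ and $n$. In particular $P_n(X)\simeq\Omega^{\infty-n}\bP(X)$.
\end{prop}

\begin{proof}
We must show that the square formed by $B_-\cap B_+$, $B_\pm$ and $B$ is homotopy cartesian. That is, its total fiber is contractible, and $B_-\cap B_+$ hits every component of the homotopy pullback. By wrapping, it is enough to prove this for the subgroups that are periodic in $x_1,\dots,x_n$.

A periodic isotopy $h$ descends to $X\times J_k\times\T^n\times\R$. Apply Theorem \ref{isotopy}(1) to the embedding that is $h$ near the wall $x_{n+1}=0$ and the identity outside a large compact set. We get a compactly supported isotopy that agrees with $h$ near the wall, and its lift $f$ lies in $B_-\cap B_+$. The isotopy $f^{-1}h$ is the identity near the wall, so it is the product of its two halves. Hence $h\in B_-B_+$, with periodic factors.
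\end{proof}

\subsection{Group actions and $h$-cobordisms}
Let $M$ be a locally linear $G$-manifold without boundary. A manifold with boundary is treated through its interior, which amounts to working relative to the boundary. The orbit space $M/G$ is a CS set, filtered by the dimensions of the orbit type components, and
\begin{equation}\label{orbit}
P^k_n(M)\cong P^k_n(M/G).
\end{equation}
Here the left side consists of equivariant homeomorphisms. To see this, view a simplex on the right as a homotopy in the last coordinate of $J_k$. It ends at the identity, so it preserves the components of the strata, and hence orbit types. It therefore lifts by Palais' covering homotopy theorem \cite[II.7.3]{Bre}, and the lift is unique because $G$ is finite.

Let $\rho$ be the regular representation and $Q=[-1,1]^G$ its unit cube, which we identify radially with $D(\rho)$. We define
\[ \bP_G(M)=\colim_m\bP(M\times Q^m),\qquad\bH^G(M)=\Sigma\bP_G(M). \]

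Now let $X$ be a CS set or one of the $G$-manifolds $M\times Q^m$, and put $Z=X\times J_k\times\R$. A \emph{marked space} is a filtered space $W$, with $G$-action in the second case, whose germ at infinity is identified with that of $Z$. Note that $Z\cong X\times I^{k+1}\times[0,\infty)$. So for compact $X$, a marked space is a compact cobordism on $X\times I^{k+1}$ with an infinite collar attached. Juxtaposition along $\R$ makes the isomorphism classes of marked spaces into a monoid.

\begin{defn}
An \emph{invertible $h$-cobordism} is a marked space whose class is a unit. Their moduli space is the realization of the simplicial groupoid of trivializable families of them over simplices. Let $\sH^\infty(X)$ be the colimit of these moduli spaces over $k$, along $W\mapsto W\times I$. Let $\sH^\infty_G(M)=\colim_m\sH^\infty(M\times Q^m)$.
\end{defn}

\begin{prop}\label{hcob}
There are equivalences $\sH^\infty(X)\simeq\Omega^{\infty-1}\bP(X)$ and $\sH^\infty_G(M)\simeq\Omega^\infty\bH^G(M)$.
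\end{prop}

\begin{proof}
For $h\in B=P^k_1(X)$, let $W_h$ be the space $Z$, marked by $h$ near $x_1=+\infty$ and by the identity near the rest of infinity. An isomorphism $W_h\to W_{h'}$ is an element $f\in B_+$ with $h'^{-1}fh\in B_-$. So $h\mapsto W_h$ is a fully faithful functor on the groupoid of the two-sided action of $B_+\times B_-$ on $B$. Every isotopy lies in $B_-B_+$ by the proof of Proposition \ref{omega}, so the families $W_h$ are trivializable. The juxtaposition of $W_h$ and $W_{h'}$ is $W_{h\mathsf t_ch'\mathsf t_{-c}}\cong W_{hh'}$, so each $W_h$ is invertible.

Conversely, let $W$ have inverse $W'$. The two bracketings of the doubly infinite juxtaposition $\cdots WW'WW'\cdots$ trivialize it in two ways. The trivializations differ by a periodic, hence bounded, homeomorphism $h\in B$. The two bracketings of $WW'WW'\cdots$ then give an isomorphism $W\cong W_h$.

The moduli space is therefore the homotopy orbit space of $B$ by the contractible group $B_+\times B_-$. This description commutes with stabilization, and Proposition \ref{omega} finishes the proof.
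\end{proof}

\begin{rem}\label{invertible}
The proof shows that invertible $h$-cobordisms are $h$-cobordisms in the usual sense. Conversely, let $M$ be compact and let $m$ and $k$ be large. Steinberger's $s$-cobordism theorem \cite{Ste} classifies the locally linear equivariant $h$-cobordisms on $M\times Q^m\times I^k$ by an additive torsion that takes every value in a group. So they are all invertible. We do not use this in the proofs.
\end{rem}

\subsection{Review of the manifold case}
Let $\Wh(N)$ be the cofiber of the assembly map $N_+\wedge\bA(*)\to\bA(N)$. Recall the functoriality of $\bP$ on manifolds \cite{Hat,Enk}. An open embedding acts by extension by the identity, and the zero section of a disc bundle acts by lifting pseudoisotopies to the total space. We only need flat bundles, where the lift is canonical.

\begin{thm}\label{waldhausen}
For topological manifolds $N$ there is an equivalence $\bP(N)\simeq\Sigma^{-2}\Wh(N)$, natural with respect to this functoriality.
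\end{thm}

On infinite loop spaces this is the theorem of \cite{WJR}. The natural nonconnective form is stated in \cite[\S3]{ELPUW} and proved in \cite{Pie}. Both sides commute with directed unions, so $N$ need not be compact.

\section{Germs along a stratum as a cosheaf}\label{sec:germs}

Let $Y$ be a closed stratum of a CS set $X$. For each open $U\subseteq X$, the composite
\[ \bP(U\setminus Y)\longrightarrow\bP(U)\longrightarrow\bP(U\cap Y) \]
is strictly trivial. Let $\bF(U)$ be its total fiber, that is, the fiber of the map from the first term to the fiber of the second map. In this section we show that $\bF$ is local on $X$.

\begin{defn}
A functor from the open subsets of a space to spectra is a \emph{cosheaf} if it vanishes on $\emptyset$, takes the square formed by $U_1\cap U_2$, $U_1$, $U_2$ and $U_1\cup U_2$ to a pushout, and takes directed unions to colimits.
\end{defn}

Write $X'=X\times J_k$ and $Y'=Y\times J_k$. Let $R^k(U)$ be the kernel of $P^k_0(U)\to P^k_0(U\cap Y)$. For a locally closed subset $A\subseteq Y$, let $\sG^k(A)$ be the simplicial group of germs along $A\times J_k$ of families of open embeddings into $X'$. We require that they fix $Y'$ pointwise, and that they are the identity germ outside a compact subset of $A\times J_k$. We allow $k=\infty$ by passing to the colimit.

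\begin{lem}\label{sequences}
Let $U\subseteq X$ and $W'\subseteq W\subseteq Y$ be open. The following are homotopy fiber sequences:
\begin{gather}
R^k(U)\longrightarrow P^k_0(U)\longrightarrow P^k_0(U\cap Y),\label{seq1}\\
P^k_0(U\setminus Y)\longrightarrow R^k(U)\longrightarrow\sG^k(U\cap Y),\label{seq2}\\
\sG^k(W')\longrightarrow\sG^k(W)\longrightarrow\sG^k(W\setminus W').\label{seq3}
\end{gather}
\end{lem}

\begin{proof}
In each case the first group is the kernel of the second map, so it suffices to lift isotopies.

We claim that an isotopy $h$ of $Y'$ with compact support in an open set $O\subseteq X'$ extends to an isotopy of $X'$ with compact support in $O$. By Theorem \ref{isotopy}(2), we may assume that $h$ is supported in an open set $B\subseteq Y'$ that has a product neighborhood $B\times cL\subseteq O$. An extension is then
\[ (y,z)\longmapsto(h_{\beta(z)t}(y),z), \]
where $\beta\colon cL\to[0,1]$ has compact support and equals $1$ at the vertex. This proves the claim, and \eqref{seq1} follows.

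For the other two sequences, let $A\subseteq U\cap Y$ be closed in $U$. It is enough to show that every isotopy $g$ in $\sG^k(A)$ is the germ of an isotopy in $R^k(U)$. We work inside $U\times J_k$. Choose a relatively compact open set $O$ containing the support of $g$, and let $C$ be the union of $A\times J_k$ and the complement of $O$. Extend $g$ by the identity to a germ along $C$. It is locally a homeomorphism and fixes $C$ pointwise, so it is an open embedding on a neighborhood of $C$. By Theorem \ref{isotopy}(1) it agrees near $C$ with an isotopy $f$ of $U\times J_k$. The restriction of $f$ to $Y'$ has compact support in the complement of $C$. By the claim, it extends to an isotopy $f'$ with compact support in the complement of $C$. Then $f'^{-1}f$ lies in $R^k(U)$ and has germ $g$.
\end{proof}

\begin{thm}\label{excision}
The functor $\bF$ is a cosheaf on $X$.
\end{thm}

\begin{proof}
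It vanishes on $\emptyset$, and it preserves directed unions because supports are compact. Let $U_1$ and $U_2$ be open. We show that the total fiber of their square under $\bF$ is contractible. By Proposition \ref{omega}, its $n$th space is a finite homotopy limit of groups $P_n(-)$. By wrapping, it is enough to treat $n=0$, with $X\times\T^n$ in place of $X$.

By \eqref{seq1} and \eqref{seq2}, the zeroth space of $\bF(U)$ is naturally equivalent to $\Omega\sG^\infty(U\cap Y)$. Put $W_i=U_i\cap Y$. The sequences \eqref{seq3} for $W_1\cap W_2\subseteq W_1$ and for $W_2\subseteq W_1\cup W_2$ have the same base $\sG^\infty(W_1\setminus W_2)$. Hence the square formed by their fibers and total spaces is homotopy cartesian.
\end{proof}

\section{The transfer map $\bP(Y)\to\bP(X)$}\label{sec:transfer}

In this section we split the restriction of pseudoisotopies to a closed stratum. We do this in a setting that covers both strata of CS sets and fixed sets of group actions.

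Let $\Gamma$ be a finite group, and let $X$ be a finite-dimensional filtered $\Gamma$-space with lowest stratum $Y$. Assume that each $y\in Y$ has a $\Gamma_y$-invariant neighborhood $A\times cL$, with $Y$ corresponding to $A$. Here $A$ is a representation of $\Gamma_y$ and $L$ is a compact filtered $\Gamma_y$-space. Let $H\leq\Gamma$ be a normal subgroup that acts trivially on $Y$. Throughout the section, $V$ denotes an orthogonal representation of $\Gamma/H$.

\subsection{Stable normal microbundles}
\begin{defn}
A \emph{$V$-bundle} over $Y$ is a filtered $\Gamma$-space $E$ over $Y$, whose lowest stratum is identified over $Y$ with $Y\times V$, and which is locally trivial in the following sense. Each $y$ has a $\Gamma_y$-invariant neighborhood $O$ with a $\Gamma_y$-homeomorphism $O\times V\times cL\cong E|_O$ over $O$ that is the identity on $O\times V$. A \emph{$V$-microbundle} is defined in the same way, with all spaces replaced by their germs along the zero section $Y\times0$.

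A \emph{cone bundle} is a $V$-bundle that is the fiberwise open cone on a bundle $S\supseteq Y\times S(V)$, where $S$ has fibers $S(V)*L$ and is locally trivial in the same sense.
\end{defn}

The condition on $O\times V$ can always be arranged: if a chart restricts to $\alpha$ on the lowest stratum, we precompose it with $\alpha^{-1}\times\id_{cL}$. Since the charts are equivariant for the stabilizers, the usual proof of the covering homotopy theorem applies to $V$-bundles and to the bundles $S$, using invariant partitions of unity.

We will twice use a fact from dimension theory. The space $Y$ can be covered by finitely many discrete families of compact sets $\Gamma\times_KC$, each lying in the orbit of a chart with stabilizer $K$. We call these sets \emph{pieces}.

The next lemma is a stratified form of Milnor's theorem on stable normal microbundles \cite{Mil}. The proof borrows the idea of a dominating spray from \cite{Gro}.

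\begin{lem}\label{micro}
For some $V$ there is a map $\pi$, from a neighborhood of $Y\times0$ in $X\times V$ to $Y$, that satisfies $\pi(y,v)=y$ and makes $X\times V$ a $V$-microbundle.
\end{lem}

\begin{proof}
Cover $Y$ by $m$ discrete families of pieces. For a piece $C\subseteq A\subseteq A\times cL$, choose a $K$-invariant function $\beta$ on $A\times cL$ with compact support. Choose it to be a positive constant near $C$ and $1$-Lipschitz in $A$, and so that the supports in each family are discrete. For $a\in A$, the formula
\[ (u,z)\longmapsto\Big(u+\beta(u,z)\frac{a}{1+|a|},\ z\Big) \]
defines a homeomorphism of $X$. Doing this on each translate of the chart gives a family of homeomorphisms parametrized by $\mathrm{Ind}_K^\Gamma A$. This representation is a quotient of $V_0=\R[\Gamma/H]^{\dim Y}$. So the pieces of the $j$th family together give homeomorphisms $\phi^j_v$ of $X$, for $v\in V_0$. These are not individually equivariant, but they satisfy $\phi^j_{gv}(gx)=g\phi^j_v(x)$. Put $V=V_0^m$ and $\phi_v=\phi^1_{v_1}\circ\cdots\circ\phi^m_{v_m}$.

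The locally linear $\Gamma$-manifold $Y$ is an equivariant ANR, so there is an equivariant retraction $r$ of a neighborhood of $Y$ onto $Y$. Define
\[ \pi(x,v)=\phi_v^{-1}r\phi_v(x). \]
This is equivariant, and $\pi(y,v)=y$.

Let $y_0$ lie in a piece $C\subseteq A$ of the $j$th family. Write $V=A\oplus V''$ as $K$-representations, where $A$ lies in the $j$th factor and the projection to $A$ is the parameter $a$ of this chart. Near $(y_0,0)$, the map
\[ Y\times V\longrightarrow Y\times Y\times V'',\qquad(y,v)\longmapsto(y,\phi_v(y),v'') \]
is injective. Indeed, $v''$ determines all the factors of $\phi_v$ except the $j$th, and that factor is a translation which determines $a$. By invariance of domain, the map is an open embedding. It follows that
\[ X\times V\longrightarrow Y\times X\times V'',\qquad(x,v)\longmapsto(\pi(x,v),\phi_v(x),v'') \]
is an open embedding near $(y_0,0)$. Its inverse sends $(y,x',v'')$ to $(\phi_v^{-1}x',v)$, where $v$ is the unique solution of $\phi_v(y)=r(x')$ with the given component $v''$. This embedding preserves strata and is $\Gamma_{y_0}$-equivariant. So $\pi$ is locally a projection with fiber $A\times V''\times cL=V\times cL$.
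\end{proof}

\subsection{From microbundles to cone bundles}
We need the Kister--Mazur theorem in this setting. We follow the proof by open regular neighborhoods due to Siebenmann, Guillou and H\"ahl \cite{SGH}.

\begin{lem}\label{kister}
Every $V$-microbundle $E$ over $Y$ is isomorphic to the germ of a $V$-bundle.
\end{lem}

\begin{proof}
In this proof, a neighborhood is an invariant open neighborhood of the zero section. A \emph{move} is a homeomorphism of $E$ over $Y$ that is the identity near the zero section, and whose support is proper over $Y$. For neighborhoods $A\subseteq B$, write $A\prec B$ if $A$ can be carried into every neighborhood by a move supported in $B$. Call a neighborhood \emph{regular} if it is the union of a chain $N_0\prec N_1\prec\cdots$.

\textbf{Step 1.} \emph{For every $B$ there is an $A\prec B$.}
Cover $Y$ by $m$ discrete families of pieces. Over a slightly larger compact set around each piece, use a chart to choose a closed radial tube contained in $B$. A \emph{shrink of type $j$} is a move, supported in the tubes of the $j$th family, that pushes points radially inwards. For a neighborhood $N$, let $N^\flat$ consist of the points of $N$ whose inward radial segment lies in $N$, in every tube that contains them. This is a neighborhood, and every shrink carries it into $N$. Let $N^{(m)}$ be the result of applying $\flat$ $m$ times.

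Choose $N$ so that over each piece it lies in the tube of half the radius, and put $A=N^{(m)}$. Given a neighborhood $N'$, choose a shrink $u_j$ of type $j$ that carries the half tubes over the pieces of the $j$th family into $N'^{(m)}$. Consider a point of $A$ over such a piece. It stays in $N$ under $u_{j-1}\cdots u_1$, is sent into $N'^{(m)}$ by $u_j$, and then stays in $N'$. So $u_m\cdots u_1$ carries $A$ into $N'$.

\textbf{Step 2.} \emph{Regular neighborhoods exist.}
Suppose $A\prec D$. Choose $A'\prec B'\prec D$, and a move $u$ supported in $D$ with $u(A)\subseteq A'$. Then $A\prec u^{-1}(B')\prec D$. Iterating gives a chain.

\textbf{Step 3.} \emph{Two regular neighborhoods are homeomorphic over $Y$, by a homeomorphism that is the identity near the zero section.}
First observe that if $A\prec B\subseteq C\prec D$, then some move fixes $A$ pointwise and carries $C$ into $B$. Indeed, let $f$ be a move with $f(C)\subseteq B$. Let $u$ be a move supported in $B$ that carries $A$ into a neighborhood on which $f$ is the identity. Then $u^{-1}fu$ has both properties.

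Let $(N_a)$ and $(N'_a)$ be two chains. Suppose that $g_a$ is a move with $g_a(N_a)\subseteq N'_a$; there is one for $a=1$. Apply the observation to
\[ g_a(N_{a-1})\prec g_a(N_a)\subseteq N'_{a+1}\prec N'_{a+2} \]
to get a move $f$, and put $g'=f^{-1}g_a$. Then $g'(N_a)\supseteq N'_{a+1}$. Apply it again to
\[ N'_a\prec N'_{a+1}\subseteq g'(N_{a+1})\prec g'(N_{a+2}) \]
to get $f'$, and put $g_{a+1}=f'g'$. Then $g_{a+1}(N_{a+1})\subseteq N'_{a+1}$ and $g_{a+1}(N_a)\supseteq N'_a$, and $g_{a+1}$ agrees with $g_a$ on $N_{a-1}$. The limit of the $g_a$ is the required homeomorphism.

Now let $N$ be a regular neighborhood. Its restriction to a small compact neighborhood of $y\in Y$ is regular for the group $\Gamma_y$, and so is an open radial tube. By Step 3, $N$ is locally trivial with fiber $V\times cL$. The lowest stratum of $N$ is a regular neighborhood in $Y\times V$. So Step 3 identifies it with $Y\times V$, without changing the germ. This makes $N$ a $V$-bundle.
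\end{proof}

\begin{thm}\label{tubular}
There are a representation $V$, a cone bundle $T$ over $Y$ with lowest stratum $Y\times V$, and an open embedding $e$ of a neighborhood of the zero section of $T$ into $X\times V$, such that $e(y,v)=(y,v)$ on the lowest stratum.
\end{thm}

\begin{proof}
By Lemmas \ref{micro} and \ref{kister}, the germ of $X\times V_1$ along $Y\times0$ is that of a $V_1$-bundle $E$, for some $V_1$. Put $V=V_1\oplus\R$. Let $S$ be the fiberwise one-point compactification of $E$. Stereographic projection identifies its fiber $(V_1\times cL)^+$ with $S(V)*L$. So the fiberwise open cone $T$ on $S$ is a cone bundle. It contains $E\times(0,\infty)$ as a neighborhood of the section $Y\times w$, where $w\in S(V)$ is the fixed vector corresponding to $0\in V_1$.

Translating the lowest stratum by $tw$, for $t\in I$, makes $T\times I$ into a $V$-bundle over $Y\times I$. By the covering homotopy theorem, there is a homeomorphism of $T$ over $Y$ that is translation by $w$ on the lowest stratum. We thus get an open embedding of a neighborhood of the zero section of $T$ into $X\times V_1\times\R$. On the lowest stratum it has the form $\id_Y\times\chi$, where $\chi$ is a germ of an equivariant homeomorphism of $V$ at $0$. Composing with $\id_X\times\chi^{-1}$ gives $e$.
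\end{proof}

\subsection{Construction of the transfer}
\begin{prop}\label{transfer}
Let $V$ be as in Theorem \ref{tubular}. For invariant open sets $U\subseteq X$ and $\Gamma$-spaces $F$, there is a map
\[ \tau\colon\bP((U\cap Y)\times F)\longrightarrow\bP(U\times D(V)\times F) \]
whose composite with restriction to $(U\cap Y)\times D(V)\times F$ is stabilization by $D(V)$. The map and this identification are natural for inclusions of the sets $U$, and for open embeddings and stabilizations of $F$.
\end{prop}

\begin{proof}
We omit the factor $F$, which is carried along unchanged. Put $W=U\cap Y$. Let $D$ be the fiberwise closed cone on the bundle $S$ underlying $T$. Consider the automorphisms of $S|_W\times J_k\times\R^n$ that cover some $h\in P^k_n(W)$ and restrict to $h\times\id$ on the trivial $S(V)$-subbundle. Let $\widetilde P^k_n(W)\leq P^k_n(D|_W)$ be the subgroup of those simplices that are fiberwise cones on such automorphisms.

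The projection $\widetilde P^k_n(W)\to P^k_n(W)$ is a trivial Kan fibration. To lift a $q$-simplex, we must extend a bundle isomorphism that is prescribed in three places: over $\partial\Delta^q$, outside a compact subset of $W$, and where the last coordinate of $J_k$ is at least some $c$. The pair $(\Delta^q\times[0,c],\ \partial\Delta^q\times[0,c]\cup\Delta^q\times c)$ is homeomorphic to $(\Delta^q\times I,\Delta^q\times0)$. So the extension exists by the relative covering homotopy theorem. The construction \eqref{structure} applies to these groups, and gives a spectrum $\widetilde\bP(W)\simeq\bP(W)$.

Next let
\[ T_U=\{z\in T\ :\ [0,1]\cdot z\subseteq e^{-1}(U\times V)\}. \]
This is a fiberwise star-shaped open neighborhood of the zero section in $T|_W$, and it increases with $U$. By Lemma \ref{basic}(2), applied to radial scaling, $\bP(T_U)\to\bP(T|_W)$ is an equivalence. We define $\tau$ by the zigzag
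\[ \bP(W)\xleftarrow{\sim}\widetilde\bP(W)\to\bP(D|_W)\overset{\kappa}{\cong}\bP(T|_W)\xleftarrow{\sim}\bP(T_U)\xrightarrow{e}\bP(U\times V)\overset{\kappa}{\cong}\bP(U\times D(V)). \]
Every map in it is induced by homomorphisms with the stated naturality.

Restrict the zigzag to lowest strata. The first two maps become stabilization by $D(V)$. The two maps out of $\bP(T_U)$ become the same equivalence, because $e$ is the inclusion on the lowest stratum. They therefore cancel, and so do the two instances of $\kappa$.
\end{proof}

\section{The fiber of the assembly map}\label{sec:assembly}

We now combine excision, the transfer and the Alexander trick. Let $Z$ be a finite-dimensional metrizable space, with a basis $\mathcal B$ for its topology. For a functor $\bE$ from open subsets of $Z$ to spectra, put
\[ \Lambda\bE(U)=\cofib\Big(\hocolim_{B\in\mathcal B,\ B\subseteq U}\bE(B)\longrightarrow\bE(U)\Big). \]

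\begin{lem}\label{localize}
If $\bE$ vanishes on $\mathcal B$, then $\bE\simeq\Lambda\bE$. If the fiber of a map $\bE\to\bE'$ is a cosheaf, then $\Lambda\bE\to\Lambda\bE'$ is an equivalence.
\end{lem}

\begin{proof}
The first claim is clear. Since $\Lambda$ is exact, for the second it suffices to show that $\Lambda$ kills cosheaves. A cosheaf satisfies descent for all open covers, so it extends to a colimit-preserving functor on sheaves of spaces on $Z$. Equivalences of such sheaves are detected on stalks, because $Z$ has finite covering dimension \cite[7.2.1.12, 7.2.3.6]{Lur}. The stalk of $\hocolim_{B\subseteq U}B$ at $z\in U$ is the nerve of the cofiltered poset of those $B$ that contain $z$. It is contractible, so $\hocolim_{B\subseteq U}B\to U$ is an equivalence of sheaves.
\end{proof}

We also use the following observation. Suppose that $\bE'\to\bE\to\bE''$ has trivial composite, and that $\bB\to\bE$ is a map for which $\bB\to\bE''$ is an equivalence. Then the fiber of $\bE'\vee\bB\to\bE$ is the total fiber of the sequence.

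\subsection{Stratified spaces}
\begin{thm}\label{stratified_thm}
Let $X$ be a CS set, and let $\mathcal B$ be any basis of conical charts. Then $\bP\simeq\Sigma^{-2}\Lambda\bA^\str$ as functors on open subsets of $X$. In particular $\bP(X)\simeq\Sigma^{-2}\Wh^\str(X)$.
\end{thm}

\begin{proof}
Let $Y$ be the lowest nonempty stratum. Proposition \ref{transfer} for the trivial group, together with Lemma \ref{basic}(3), gives a natural section of $\bP(U)\to\bP(U\cap Y)$. By Theorem \ref{excision}, the fiber of the resulting map
\[ \bP(U\setminus Y)\vee\bP(U\cap Y)\longrightarrow\bP(U) \]
is a cosheaf. Now repeat the argument in $X\setminus Y$. A cosheaf on $X\setminus Y$ gives one on $X$ by evaluation on $U\setminus Y$, and cosheaves are closed under extensions. So by induction we get a natural map
\[ \bigvee_i\bP(U\cap X_i)\longrightarrow\bP(U) \]
whose fiber is a cosheaf. The target vanishes on $\mathcal B$ by Lemma \ref{basic}(1). Hence Lemma \ref{localize} and Theorem \ref{waldhausen} give
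\[ \bP\simeq\Lambda\bP\simeq\Lambda\bigvee_i\bP(-\cap X_i)\simeq\Sigma^{-2}\Lambda\bigvee_i\Wh(-\cap X_i). \]
Finally, the fiber of $\bA(U\cap X_i)\to\Wh(U\cap X_i)$ is the cosheaf $(U\cap X_i)_+\wedge\bA(*)$. So we may replace $\Wh$ by $\bA$ inside $\Lambda$.
\end{proof}

\subsection{Locally linear $G$-manifolds}
Let $\Wh^G(M)$ be the cofiber of the assembly map $\bA^G_\%(M)\to\bA^G(M)$. For a $G$-space $Z$, write $Z_H$ for the set of points with isotropy group exactly $H$. We recall from \cite[\S4]{MM22} that the projection
\begin{equation}\label{free}
\colim_m\,(Z\times Q^m)_H\longrightarrow Z^H
\end{equation}
is a weak equivalence. The group $WH$ acts freely on the source.

\begin{thm}\label{equivariant_thm}
Let $M$ be a locally linear $G$-manifold. There is an equivalence $\bP_G(U)\simeq\Sigma^{-2}\Wh^G(U)$, natural in the invariant open subsets $U\subseteq M$.
\end{thm}

\begin{proof}
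We regard functors of $U$ as functors on the open subsets of $M/G$.

\textbf{Step 1.} \emph{The filtration by orbit types.}
List the conjugacy classes of subgroups as $(H_1),(H_2),\dots$, with nonincreasing orders. For a $G$-space $Z$, let $Z_j$ be the set of points of orbit type $(H_j)$, and let $Z_{\geq j}=\bigcup_{i\geq j}Z_i$. Then $Z_{\geq j}$ is open in $Z$, and $Z_j$ is closed in $Z_{\geq j}$. Put
\[ \bP_{\geq j}(U)=\colim_m\bP\big((U\times Q^m)_{\geq j}\big),\qquad\bP_{=j}(U)=\colim_m\bP\big((U\times Q^m)_j\big). \]
In the first colimit we stabilize by $Q$ and extend by the identity. In the second we use the restrictions of these maps. Thus $\bP_{\geq1}=\bP_G$, and we have sequences
\begin{equation}\label{layer}
\bP_{\geq j+1}\longrightarrow\bP_{\geq j}\longrightarrow\bP_{=j}
\end{equation}
with trivial composite. Using $\kappa$ and \eqref{orbit}, the $m$th stage of \eqref{layer} is the sequence of Section \ref{sec:germs} for a closed stratum of the CS set $(M\times m\rho)_{\geq j}/G$, evaluated on the preimage of $U$. By Theorem \ref{excision}, the total fiber of \eqref{layer} is a colimit of cosheaves on $M/G$. So it is a cosheaf.

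Fix $j$ and write $H=H_j$. On orbit spaces, the maps defining $\bP_{=j}$ are lifts to flat $Q^H$-bundles followed by open embeddings. So Theorem \ref{waldhausen} and \eqref{free} give a natural equivalence
\begin{equation}\label{graded}
\bP_{=j}(U)\simeq\Sigma^{-2}\Wh(U^H_{hWH}).
\end{equation}

\textbf{Step 2.} \emph{Splitting the filtration.}
Let $\Gamma=N_GH$. In this step, a superscript on $\bP$ indicates the group that acts. Put $F_m=(Q^m)_H$, an open subset of $(Q^H)^m$, and define
\[ \bB_j(U)=\colim_m\bP^\Gamma(U^H\times F_m), \]
using stabilization by $Q^H$ and the inclusions $F_m\times Q^H\subseteq F_{m+1}$. We construct a map $\bB_j\to\bP_{\geq j}$ from three choices, none of which depends on $m$ or $U$.

First, apply Proposition \ref{transfer} to the $\Gamma$-space $M$, filtered by $M^H\subseteq M$. Embed the resulting representation $V$ in the restriction of $a\rho$ to $\Gamma$, for some $a\geq1$.

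Second, let $Q'$ be the unit disc in the orthogonal complement of $\rho^H$. Identify $Q$ radially with $Q^H\times Q'$, as $\Gamma$-spaces. Then $O_m=F_m\times Q'^m$ is a $\Gamma$-invariant open subset of $Q^m$, and $O_m\times Q\subseteq O_{m+1}$. The isotropy groups of $\Gamma$ on $O_m$ are contained in $H$, and $O_m^H=F_m$.

Third, choose an open $G$-embedding $G\times_\Gamma a\rho\to Q^a$, as a tubular neighborhood of an interior orbit with isotropy group $\Gamma$. It induces open $G$-embeddings
\[ G\times_\Gamma(U\times a\rho\times O_m)\longrightarrow(U\times Q^{a+m})_{\geq j}. \]

Now form the composite
\begin{align*}
\bP^\Gamma(U^H\times F_m)&\xrightarrow{\ \tau\ }\bP^\Gamma(U\times D(V)\times F_m)\longrightarrow\bP^\Gamma(U\times D(a\rho)\times O_m)\\
&\ \cong\ \bP^G\big(G\times_\Gamma(U\times a\rho\times O_m)\big)\longrightarrow\bP^G\big((U\times Q^{a+m})_{\geq j}\big).
\end{align*}
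The second map stabilizes by $Q'^m$ and by the disc in the complement of $V$. All the maps are compatible with increasing $m$, so they define a natural map $\bB_j\to\bP_{\geq j}$.

The points of $G\times_\Gamma(U\times a\rho\times O_m)$ with isotropy group $H$ form the subspace $U^H\times(a\rho)^H\times F_m$. By Proposition \ref{transfer}, the composite $\bB_j\to\bP_{=j}$ is therefore stabilization by $D((a\rho)^H)$, followed by \eqref{kappa} and by the open embeddings
\[ U^H\times(a\rho)^H\times F_m\longrightarrow(U\times Q^{a+m})_H. \]
These are maps of free $WH$-manifolds over $U^H$. In the colimit they give a weak equivalence, by \eqref{free} for $Z=*$ and for $Z=U$. So $\bB_j\to\bP_{=j}$ is an equivalence by Theorem \ref{waldhausen}.

\textbf{Step 3.} \emph{Assembly.}
By Steps 1 and 2, the fiber of $\bP_{\geq j+1}\vee\bB_j\to\bP_{\geq j}$ is a cosheaf for every $j$. Hence so is the fiber of $\bigvee_j\bB_j\to\bP_G$. Let $\mathcal B$ be the basis of $M/G$ given by the tubes $G\times_KA$, where $A$ is a representation of $K$. The functor $\bP_G$ vanishes on $\mathcal B$, by Lemma \ref{basic}(1) for the $K$-representations $A\oplus m\rho$. So Lemma \ref{localize} and \eqref{graded} give
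\[ \bP_G\simeq\Sigma^{-2}\Lambda\bigvee_{(H)}\Wh\big((-)^H_{hWH}\big)\simeq\Sigma^{-2}\Lambda\bA^G. \]
The second equivalence holds because $(U^H_{hWH})_+\wedge\bA(*)$ is a cosheaf. Finally, $\bA^G_\%$ is a cosheaf, since each functor $U\mapsto U^H$ takes open covers to homotopy colimits. The assembly map is an equivalence on tubes, since they are $G$-homotopy equivalent to orbits. So Lemma \ref{localize} gives $\Lambda\bA^G\simeq\Lambda\Wh^G\simeq\Wh^G$.
\end{proof}

Together with Proposition \ref{hcob}, this proves the Main Theorem.

\subsection{Consequences}
The homotopy type of $\sH^\infty_G(M)$ depends only on the $G$-homotopy type of $M$. It also splits over conjugacy classes of subgroups, although the factors are not those of the smooth formula.

\begin{cor}\label{splitting}
The spectrum $\bH^G(M)$ is the wedge, over the conjugacy classes $(H)$, of the fibers of the $WH$-equivariant assembly maps for $Z\mapsto\bA(Z_{hWH})$ at $Z=M^H$.
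\end{cor}

\begin{proof}
The source of this $WH$-assembly map is a $G$-homology theory in the variable $M$. The map is an equivalence when $M$ is an orbit, since $M^H$ is then a finite $WH$-set. So by \cite[Theorem 6.3]{DL}, it is the $G$-assembly map for the summand $(H)$ of \eqref{tomdieck}.
\end{proof}

\begin{exmp}
Let $G=C_p$. Replacing $\bA$ by $\Wh$ does not change the cofiber of assembly, and $\Wh(*)\simeq*$. Hence
\[ \Wh^G(M)\simeq\Wh(M^G)\vee\cofib\big(M^G_+\wedge\Wh(BG)\to\Wh(M_{hG})\big). \]
For a linear sphere with connected fixed set, the fixed points cancel the Whitehead group of $C_p$. This is the phenomenon in Weinberger's example \cite[\S1]{GIMM}.
\end{exmp}

\begin{exmp}\label{negativeK}
Let $G$ act trivially on $S^m$, with $m\geq2$. The summand $H=1$ of the assembly map is $S^m_+\wedge\bA(BG)\to\bA(S^m\times BG)$. After we split off $\bA(BG)$, the target is $(m-1)$-connected. So there is a surjection
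\[ \pi_{m-1}\sH^\infty_G(S^m)\longrightarrow\pi_{-1}\bA(BG)=K_{-1}(\Z G). \]
For $G=C_6$ the target is $\Z$ \cite{Car}. These classes do not come from the assembly map of connective $A$-theory.
\end{exmp}

\begin{cor}\label{npc}
Let $G$ act by isometries on a closed Riemannian manifold $M$ of nonpositive sectional curvature. Then $\pi_*\bH^G(M)\otimes\Q=0$.
\end{cor}

\begin{proof}
Each component $F$ of $M^H$ is closed and totally geodesic. Let $\Pi$ be the fundamental group of the corresponding component of $M^H_{hWH}$. It acts properly, cocompactly and isometrically on the universal cover of $F$. So $\Pi$ is a CAT(0) group, and this cover is its classifying space for proper actions. The corresponding summand of the map in Corollary \ref{splitting} is thus the assembly map for $\bA(B\Pi)$ and the family of finite subgroups.

The assembly map for the family of virtually cyclic subgroups is an equivalence by \cite[Theorem 1.1]{ELPUW}. Passing from finite to virtually cyclic subgroups is a rational equivalence in the $K$-theory of integral group rings \cite[Theorem 0.3]{LS}. The same holds in $A$-theory, because the linearization $\bA(B\Pi')\to\mathbf K(\Z\Pi')$ is a rational equivalence for every group $\Pi'$.
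\end{proof}

\begin{rem}
It is suggested in \cite[\S1]{GIMM} that the smooth formula $\prod_{(H)}\sH^\infty(M^H_{hWH})$ should hold in the PL category. It fails for $M=*$ and $G=C_3$. The simplicial group of equivariant PL pseudoisotopies of $Q^m$ relative to the boundary is contractible: a family over $\partial\Delta^q$ extends over $\Delta^q$ by coning from the center of the free face of $\Delta^q\times Q^m\times I$. So the identity component of the stable equivariant PL $h$-cobordism space is contractible. On the other hand, the nonequivariant PL and topological spaces agree \cite{WJR}, and
\[ \pi_2\sH^\infty(BC_3)\otimes\Q\cong K_3(\Z C_3)\otimes\Q\cong\Q. \]
We do not determine the equivariant PL space here.
\end{rem}

\section{The stable range}\label{sec:range}

It remains to compare $\bP(X)$ with the pseudoisotopies of $X$ itself. For a smoothable manifold $N$ of dimension at least $\max(2r+7,3r+4)$, the map $P(N)\to P_0(N)$ is $r$-connected. This is Igusa's theorem \cite{Igu}, in the topological form given in \cite[\S1.4]{WJR}. It passes to noncompact $N$ by exhaustion.

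\begin{thm}\label{range}
Let $X$ be a CS set whose nonempty strata are smoothable and have dimension at least $\max(2r+7,3r+4)$. Then $\pi_qP(X)\to\pi_q\bP(X)$ is injective for $1\leq q<r$ and surjective for $2\leq q\leq r$.
\end{thm}

\begin{proof}
For any of our groups that depend on $k$, let $\Phi$ denote the homotopy fiber of the map from $k=0$ to $k=\infty$. Call the group \emph{good} if $\pi_q\Phi=0$ for $1\leq q<r$. This property is preserved by extensions and by directed colimits. We show that $P_0(X)$ is good, by induction on the number of nonempty strata.

Let $Y$ be the lowest one, of dimension $i$. The group $P_0(Y)$ is good by Igusa's theorem, and $P_0(X\setminus Y)$ is good by induction. By \eqref{seq1} and \eqref{seq2}, it is enough to show that $\sG(Y)$ is good. Choose a smooth triangulation of $Y$, so fine that each open star lies in a conical chart. Every compact subset of $Y$ lies in a finite union of open stars. We can build such a union through open sets, adding one open simplex at a time in order of decreasing dimension. By \eqref{seq3}, it is enough to show that $\sG(\sigma)$ is good for each open simplex $\sigma$. We may therefore assume that
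\[ \sigma=\R^a\times0\subseteq\R^a\times\R^p\times cL,\qquad a+p=i. \]

Let $Z=\R^a\times\T^p\times cL$, and consider the germ maps
\begin{equation}\label{torus}
R^k(Z)\longrightarrow\sG^k(\R^a\times\T^p)\longrightarrow\sG^k(\sigma).
\end{equation}
By passing to the universal cover of $\T^p$, the composite factors through the subgroup of $P^k_p(\R^a\times cL)$ that fixes the lowest stratum pointwise. The Alexander trick of Lemma \ref{basic}(1) contracts this subgroup for every $k$. So the composite is zero on $\pi_q\Phi$. It remains to show that both maps in \eqref{torus} are surjective on $\pi_q\Phi$ for $1\leq q<r$.

For the second map, represent a given class by finitely many germs. For a small ball $B\subseteq\R^p$, they extend compatibly to germs along $\R^a\times B\times J_k$ that have compact support in $\R^a\times J_k$. Identify $B$ with $\R^p$ by a homeomorphism that is the identity near $0$. The germs fix the lowest stratum pointwise, so the formula for $\hat h$ in Lemma \ref{wrap} applies to them with $b=0$ and any period. Applying it in each coordinate of $\R^p$ gives periodic germs that agree with the given ones along $\sigma$. This commutes with simplicial operators and with stabilization, so it lifts the class.

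For the first map, let $Z_0=\R^a\times\T^p\times L$. By \eqref{seq2}, it is enough to show that $\pi_{q-1}\Phi P_0(Z_0\times\R)=0$. By Proposition \ref{omega}, this group is $\pi_q\Phi P_1(Z_0)$. By wrapping, each of its elements comes from $\pi_q\Phi P_0(Z_0\times S^1)$. The CS set $Z_0\times S^1$ has fewer strata than $X$. Its stratum $\R^a\times\T^{p+1}\times L_j$ has the same dimension as $\R^{i+1}\times L_j$, which is an open subset of a stratum of $X$. Its product with $\R$ embeds as an open subset of $\R^{i+2}\times L_j$, so it is smoothable by the product structure theorem \cite[Essay I]{KS}. Hence $\pi_q\Phi P_0(Z_0\times S^1)=0$ by induction.
\end{proof}

With Theorem \ref{stratified_thm}, this proves the Stratified Theorem. By \eqref{orbit} it applies to equivariant pseudoisotopies, without any gap hypothesis. When the gaps are large, the answer is the one given by equivariant $A$-theory.

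\begin{cor}
Let $M$ be a smooth $G$-manifold all of whose fixed set components have dimension at least $\max(2r+7,3r+4)$. Suppose that $M^K$ has codimension at least $c\geq3$ in $M^H$ whenever $H<K$. Then the group $P(M)$ of equivariant topological pseudoisotopies satisfies
\[ \pi_qP(M)\cong\pi_{q+2}\Wh^G(M)\qquad\text{for }2\leq q<\min(r,c-3). \]
These groups are torsion if $M$ is as in Corollary \ref{npc}.
\end{cor}

\begin{proof}
By general position, $U_H/WH\to U^H_{hWH}$ is $(c-1)$-connected for every invariant open set $U$. So $\bA^\str(U/G)\to\bA^G(U)$ is $(c-1)$-connected. It remains so after applying $\Lambda$ for the basis of tubes, since $\Lambda$ is built from colimits. Now use Theorems \ref{stratified_thm} and \ref{range}, and the equivalence $\Lambda\bA^G\simeq\Wh^G$.
\end{proof}

\end{document}
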